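\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\gff}{\mathsf{h}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}

\title[The conformal factor of a random quadrangulation]{The conformal factor of a random quadrangulation converges to the Liouville field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Build a surface from unit squares according to a uniform random quadrangulation, and map it conformally onto the sphere. We prove that the logarithm of the conformal factor, minus a constant, converges to $2/Q$ times the field of $\gamma$-Liouville quantum gravity, where $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Duplantier and Sheffield \cite{DS11} conjectured a limit of this form with coefficient $\gamma$; the coefficient turns out to be $2/Q=3\gamma/5$. We deduce that the discrete curvature, summed against a smooth function, converges without normalization. For the infinite quadrangulation its limit is an explicit Gaussian.
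\end{abstract}

\maketitle

\section{Introduction}

A planar map can be drawn conformally by circle packing, or by making each face a regular polygon and uniformizing the resulting surface. When the map is random, the cells of the drawing have very different sizes. Liouville quantum gravity (LQG) is meant to describe these sizes: it models the metric as $e^{\lambda}|dz|^2$, where $\lambda$ is a multiple of the Gaussian free field. The most basic prediction is that all cells are small. Gurel-Gurevich, Jerison and Nachmias \cite{GJN19} found a criterion for this in circle packings and verified it for the mating-of-trees map. For several models it is now also known that the counting measure of the cells converges to the LQG area measure.

In this paper we find the scaling limit of the field $\lambda$ itself, for uniformized uniform quadrangulations. This is the object of the original scaling limit conjecture of Duplantier and Sheffield \cite[Conjecture 7.1]{DS11}. The limit is the field they predicted, multiplied by $3/5$.

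We use this result to obtain the scaling limit of the discrete curvature, as conjectured by Contreras Hip and Gwynne \cite{CG24}. The proof also gives a polynomial bound on the size of the largest face. Earlier work, including the results on which we rely, is discussed in Section \ref{sec:context}.

\subsection{Uniformization and the conformal factor}

Let $\M_n$ be a uniform rooted quadrangulation of the sphere with $n$ faces. Making each face a unit square turns $\M_n$ into a Riemann surface. Sample three independent points according to area, and identify $\M_n$ with $\C\cup\{\infty\}$ by the conformal map that sends them to $0,1,\infty$. The metric of the squares then takes the form $e^{\lambda_n}|dz|^2$, and $e^{\lambda_n}$ is called the {\bf conformal factor}. The quantity $e^{-\lambda_n/2}$ measures the local size of the faces and is the analogue of the radius in a circle packing. We write $\mu_n=n^{-1}e^{\lambda_n}\,dx\,dy$ for the normalized area measure.

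Throughout, $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2=5/\sqrt6$. Let $\gff$ be the whole-plane Gaussian free field, with covariance kernel $-\log|z-w|$ modulo constants. Let $h$ be the {\bf Liouville field}, that is, the field of the unit area $\gamma$-LQG sphere with three independent area-sampled points placed at $0,1,\infty$. By \cite{DKRV16,AHS17}, after an absolutely continuous change of the probability measure,
\begin{equation}\label{eq:h}
h=\gff-\gamma\log|z|-\gamma\log|z-1|+\text{a random continuous function on }\C\,.
\end{equation}
Its area measure $\mu_h$, formally $e^{\gamma h}\,dx\,dy$, has full support and no atoms. Our main result is the following.

\begin{thm}\label{thm:main}
There are deterministic numbers $a_n=(\frac35+o(1))\log n$ such that
$$(\mu_n,\ \lambda_n-a_n)\longrightarrow\Big(\mu_h,\ \frac2Q\,h\Big)$$
in law. The topology is weak convergence in the first coordinate and $H^{-s}_\loc(\C)$, for any $s>0$, in the second.
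\end{thm}

Thus $e^{\lambda_n}$ approximates $e^{\gamma h}$ while $\lambda_n$ approximates $\frac35\gamma h$. The coefficient can be guessed from a change of coordinates $\Phi$, which adds $2\log|\Phi'|$ to $\lambda_n$ and $Q\log|\Phi'|$ to $h$. The range of $s$ is optimal because $h$ is not a function. Along the way we obtain a quantitative bound on the largest cell.

\begin{thm}\label{thm:mesh}
There is $c>0$ such that, with probability tending to $1$, every face of $\M_n$ has spherical diameter at most $n^{-c}$.
\end{thm}

\subsection{The infinite quadrangulation}

The {\bf uniform infinite planar quadrangulation} $\M_\infty$ is the local limit of $\M_n$ \cite{Kr05}. Its surface is conformally equivalent to $\C$ (see \cite{GR13} or Section \ref{sec:infinite}). Map it onto $\C$ with the center of the root face at $0$ and a uniformly random rotation, and choose the scale so that the disk $B(0,R)$ carries area $N$ of the surface. Let $\lambda_{N,R}$ be the logarithm of the conformal factor.

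\begin{thm}\label{thm:infinite}
As $N\to\infty$ and then $R\to\infty$,
$$\lambda_{N,R}\longrightarrow\frac2Q\big(\gff-\gamma\log|\cdot|\big)$$
in law in $H^{-s}_\loc(\C)$ modulo additive constants, for any $s>0$.
\end{thm}

Here we mean that $\lim_R\limsup_N$ of the Prokhorov distance is zero. The limit conjectured in \cite{DS11} is $\gamma(\gff-\gamma\log|\cdot|)$. Apart from the coefficient, there is one difference between the two statements. In \cite{DS11} the scale is set by the Euclidean area of the root face, while we set it by the surface area of a large disk. We do not treat the former normalization.

Near a vertex $v$ we have $\lambda(z)=(\frac12\deg v-2)\log|z-v|+O(1)$, and $\lambda$ is harmonic away from the vertices. Hence, for $f\in C_c^\infty(\C)$,
$$K(f):=\sum_v\Big(1-\frac{\deg v}4\Big)f(v)=-\frac1{4\pi}\int\lambda\,\Delta f\,.$$
The sum is the integral of $f$ against the {\bf discrete curvature}, divided by $2\pi$. Since $(\gff,\Delta f)$ has variance $2\pi\int|\nabla f|^2$, Theorems \ref{thm:main} and \ref{thm:infinite} give the following.

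\begin{cor}
In $\M_n$, the sum $K(f)$ converges in law to $-(h,\Delta f)/(2\pi Q)$. In $\M_\infty$, as $N\to\infty$ and then $R\to\infty$, it converges to a Gaussian variable with
$$\text{mean }\ \frac45f(0)\qquad\text{and variance }\ \frac3{25\pi}\int|\nabla f|^2\,.$$
Both limits hold jointly for finitely many $f\in C_c^\infty(\C)$.
\end{cor}

This proves \cite[Conjecture 1.3]{CG24} for this model, this embedding and smooth test functions. The conjecture allows an unspecified normalizing sequence. Here it is constant, although the number of terms in the sum diverges.

\subsection{From measures to fields}\label{sec:context}

Convergence of the counting measure to LQG was proved by Gwynne, Miller and Sheffield \cite{GMS21} for the Tutte embedding of the mating-of-trees map, by Holden and Sun \cite{HS23} for the Cardy embedding of uniform triangulations, and by Holden and Yu \cite{HY26} for the circle packing and uniformization of tree-weighted maps. Huang, Wang, Wu and Meng \cite{HWWM26} proved convergence of the metric in the circle packing of uniform simple triangulations. For the surface $\M_n$, convergence of the measure and of the metric is the case $q=1$ of a theorem in a recent preprint of OpenAI \cite{OAI26}. That theorem is our main input. The closest result on the field that we know of is the bound of \cite{CG24}, by which the analogue of $K(f)$ for a mating-of-trees map grows more slowly than any power.

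Convergence of $\mu_n$ says little about $\lambda_n$. Since $\mu_h$ is singular, one could change $\lambda_n$ by a large amount on most of the plane without affecting the limit of $\mu_n$. Moreover, $\lambda_n$ collects contributions from about $\log n$ scales. We need their sum up to an error $o(1)$, and the input comes with no rate.

The key step is Proposition \ref{prop:everywhere}. Choose at each scale any property that a piece of the map has with probability at least $1/4$. Then near almost all points of the plane, at most scales, there is a piece with the chosen property. Such pieces cover nearly all of the Lebesgue measure. Applying this to the property of lying above a median, and then to that of lying below it, forces a local, conformally invariant field to be constant. We use this for $\lambda_n+2\log\rho$, where $\rho(z)$ is the radius of the disk about $z$ of a given small mass, and we compute the limit of $\log\rho$ in the continuum.

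Several ingredients have precedents. Berestycki, Sheffield and Sun \cite{BSS23} recovered $h$ from $\mu_h$ using disks of fixed radius, and disks of fixed mass appear in \cite{DS11}. Curien \cite{Cu15} used peeling to study conformal structure. Finding good annuli around every point by independence across scales is a standard method, used for instance by Gwynne and Miller \cite{GM21}. Lemma \ref{lem:partition} is a weighted form of the mean porosity estimate of Koskela and Rohde \cite{KR97}.

We expect that in the circle packing of a uniform triangulation the logarithm of the radius, once centered, converges to $-h/Q$. We do not prove this; our argument uses the exact conformal covariance of $\lambda_n$.

\section{Proofs}

The letters $C,c$ denote positive constants that may change from line to line. We call an event {\bf likely} if its probability can be made as close to $1$ as desired, for all large $n$, by choosing the parameters in the order in which they are introduced. For a bounded open set $D$ put
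$$\|\psi\|_D=\sup\big\{|(\psi,g)|:\ \Lip(g)\le1,\ g=0\text{ outside }D\big\}\,,\qquad\|\psi\|_*=\|\psi\|_{\frac12\DD}\,,$$
where $\DD$ is the unit disk. This seminorm is dominated by the local $L^1$ norm and by the local $H^{-1}$ norm. We write $U=\C\setminus\{0,1\}$.

\subsection{Preliminaries}

For points $z,w\in\M_n$, let $d(z,w)$ be the smallest graph distance between a face containing $z$ and a face containing $w$, and let $d_{\rm sph}(z,w)$ be the spherical distance. The next theorem collects known results.

\begin{thm}\label{thm:input}
We have $\mu_n\to\mu_h$ in law. For every $\e>0$ there is $\delta>0$ such that for large $n$ the following hold with probability at least $1-\e$.
\begin{enumerate}
\item[(a)] For all $z,w$: if $d(z,w)\le\delta n^{1/4}$ then $d_{\rm sph}(z,w)\le\e$, and if $d_{\rm sph}(z,w)\le\delta$ then $d(z,w)\le\e n^{1/4}$.
\item[(b)] For every $r\in[n^{1/10},n^{1/4}]$, the edges can be split into classes of graph diameter at most $r$, each containing a fraction at least $\delta(r/n^{1/4})^5$ of all edges.
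\item[(c)] All degrees are at most $\delta^{-1}\log n$.
\end{enumerate}
\end{thm}

\begin{proof}
Color the vertices properly in black and white, with the root vertex black. The black diagonals of the faces form a uniform planar map with $n$ edges, which is the Fortuin--Kasteleyn map with $q=1$. Let $d'$ be its graph distance. The two diagonals cut each square into four triangles, called flags. Theorem 1.1 of \cite{OAI26} concerns the surface made of equilateral flags, uniformized using three area-sampled points. It states that the area measure converges to $\mu_h$, that the largest spherical diameter of a flag tends to $0$, and that for some deterministic $\alpha_n$ the set of triples $(u,v,\alpha_nd'(u,v))$ converges in law, in the Hausdorff topology, to the graph of a continuous metric on the sphere.

Adjacent flags are mirror images in both surfaces. So the conformal map from our flag onto the equilateral one extends by reflection to a conformal equivalence of the surfaces. The two normalized area measures give equal mass to each flag, so the marked points can be coupled to lie in the same flags. This proves the first assertion, and (a) with $\alpha_nd'$ in place of $n^{-1/4}d$. By \cite{Le22} we have $\max|d-d'|=o(n^{1/4})$ in probability. The diameter has order $n^{1/4}$ \cite{CS04}, so $\alpha_n\asymp n^{-1/4}$ and (a) follows.

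For (b) we use the Cori--Vauquelin--Schaeffer bijection \cite[Sections 4 and 5]{LM12}. It lists the $2n$ edges with labels $V_i$ so that the distance between edges $i<j$ is at most $V_i+V_j-2\min_{[i,j]}V+2$, and $\E|V_i-V_j|^{4p}\le C_p|i-j|^p$ for every integer $p\geq1$. By Kolmogorov's criterion it is likely that $|V_i-V_j|\le Cn^{1/4}(|i-j|/n)^{1/5}$ for all $i,j$. Take the classes to be intervals. Finally, (c) follows from \cite{GW00}, applied to the black map and to its dual.
\end{proof}

\begin{lemma}\label{lem:crude}
For every $R$, the variables $\|\lambda_n\|_{L^2(B(0,R))}/\log n$ are tight.
\end{lemma}

\begin{proof}
The positive part is controlled by $\int e^{\lambda_n}=n$. For the negative part we may assume that the graph balls of radius $4$ meeting $B(0,R)$ have Euclidean diameter at most $1$. If $z$ is at distance at least $1/4$ from all vertices in the metric of the squares, Cauchy's estimate on the flat disk about $z$ gives $\lambda_n(z)\ge-C$.

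Otherwise $z$ is within $1/4$ of a vertex, of degree $p$ say. Parametrize the cone of radius $1/2$ about it by a conformal map $f:\DD\to\C$, so that the metric is $|d(w^{p/4}/2)|$. Then $z=f(w)$ with $|w|\le2^{-4/p}$, so $|f'(w)|\le Cp$ and $\lambda_n(z)\ge-Cp(1-\log|w|)$. The circle means of $|f'|^2$ are increasing, hence $\int_\DD(1-\log|w|)^2|f'|^2\le C\int_\DD|f'|^2$. The cones are disjoint. Summing over them and using Theorem \ref{thm:input}(c) finishes the proof.
\end{proof}

The coefficient $2/Q$ comes from the next lemma. For a measure $\nu$ let
$$\rho^\nu_\e(z)=\inf\{r:\nu(B(z,r))>\e\}\,,\qquad\Lambda_\e[\nu]=-2\log\rho_\e^\nu-\tfrac35\log(1/\e)-c_0\,.$$

\begin{lemma}\label{lem:recover}
The constant $c_0$ can be chosen so that for every $D\Subset U$, we have $\|\Lambda_\e[\mu_h]-\frac2Qh\|_D\to0$ in probability as $\e\to0$.
\end{lemma}

\begin{proof}
We first consider $\gff$, normalized on a circle far from $D$. Write $\gff_r(z)$ for its circle averages, and let $T_u=\log_+(1/\rho_\e^{\mu_\gff})$ with $\e=e^{-\gamma u}$. We claim that for some constant $c_1$, as $u\to\infty$,
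\begin{equation}\label{eq:recover}
\|QT_u-u-c_1-\gff\|_D\to0\quad\text{in probability.}
\end{equation}
As $2/(\gamma Q)=3/5$, this is the assertion of the lemma for $\gff$. By scaling,
$$\gamma^{-1}\log\mu_\gff(B(z,r))=Q\log r+\gff_r(z)+W(z,r)\,,$$
where $W(z,r)$ has the law of a fixed variable $W$. This variable has exponential tails, because the mass of a disk has positive and negative moments. Hence $\E T_u(z)^2\le Cu^2$. Put $\hat T=T_u\vee(u/5)$ and $s=e^{-u/5}$. Since $Q<5$, we have $\E|\hat T(z)-T_u(z)|\to0$ uniformly on $D$.

Let $|z-z'|>4s$, and let $\mathcal G$ be generated by the field outside $B(z,2s)\cup B(z',2s)$. In $B(z,2s)$ write $\gff=\gff^0+\varphi$, where $\varphi$ is harmonic and $\mathcal G$-measurable and $\gff^0$ is an independent zero-boundary field. The process $B_t=\gff^0_{2se^{-t}}(z)$ is a Brownian motion. With $y=u+\gff_{2s}(z)+Q\log(2s)$ we have
$$\hat T(z)=\frac u5+\int_{\log2}^\infty\mathbf 1\big\{y+B_t-Qt+W(z,2se^{-t})>0\big\}\,dt\,.$$
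The variable $W(z,2se^{-t})$ differs by at most $2e^{-t}\Xi$ from its analogue for $\gff^0$, which is independent of $B_t$ and $\mathcal G$. Here $\Xi=s\sup_{B(z,s)}|\nabla\varphi|$ has a fixed law with all moments. The density of $B_t$ is bounded for $t\ge\log2$. So the conditional expectation of the integrand given $\mathcal G$ is within $C(1+\Xi)e^{-t}$ of $\Prob(y+B_t-Qt+W>0)$, where $y$ is frozen and $W$ is independent of $B$. For fixed $t$ both quantities tend to $1$ in probability, as $y\to\infty$. Furthermore,
$$\int_0^\infty\Prob(x+B_t-Qt>0)\,dt=\frac xQ+\frac1{2Q^2}\qquad\text{for }x\ge0\,,$$
and the integral is bounded for $x<0$. With $c_1=\E W+1/(2Q)$, we conclude that
$$F(z):=Q\hat T(z)-u-c_1-\gff_{e^{-u}}(z)$$
satisfies $\E[F(z)\mid\mathcal G]\to0$ in $L^2$, uniformly in $z,z'$. By conditional independence, $\E[F(z)F(z')]\to0$ uniformly for $|z-z'|>4s$. For the remaining pairs it is $O(u^2)$. The kernel of the $H^{-1}$ norm has a logarithmic singularity, so $\E\|F\mathbf 1_D\|^2_{H^{-1}}\to0$. Since $\gff_r\to\gff$ in $H^{-1}_\loc$, this proves \eqref{eq:recover}.

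Now add to $\gff$ a random function $f$ that is continuous near $\overline D$, and let $T'_u$ be the new version of $T_u$. Suppose $a\le f\le a+\delta$ near the support of a smooth function $\zeta\ge0$. For large $u$ we have $T_{u+a}\le T'_u\le T_{u+a+\delta}$ on this support. By \eqref{eq:recover}, $Q\int\zeta\,|T'_u-T_{u+a}|\le\delta\int\zeta+o(1)$, and so
$$\|\zeta\,(QT'_u-u-c_1-\gff-f)\|_D\le C\delta\int\zeta+o(1)\,.$$
Sum over a fine partition of unity, with $a$ ranging over a finite grid, and let $\delta\to0$. This gives \eqref{eq:recover} for $\gff+f$, and by \eqref{eq:h} for $h$.
\end{proof}

In particular $h$ is a function of $\mu_h$. Suppose that $\mu_n\to\mu_h$ almost surely in some coupling. Since $\mu_h$ has full support, $\rho^{\mu_n}_\e(z)\to\rho^{\mu_h}_\e(z)$ locally uniformly in $(z,\e)\in\C\times(0,1)$. Hence, whenever $\e_n\to0$ slowly enough, for all $D\Subset U$,
\begin{equation}\label{eq:slow}
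\big\|\Lambda_{\e_n}[\mu_n]-\tfrac2Qh\big\|_D\to0\quad\text{and}\quad\sup_D\rho^{\mu_n}_{\e_n}\to0\qquad\text{in probability.}
\end{equation}

\subsection{Patches and peeling}

A {\bf patch} $A$ of half-perimeter $\ell$ is a rooted planar map with a distinguished face, the hole, bounded by a simple cycle of length $2\ell$. All other faces, including the root face, are unit squares, and $|A|$ is their number. Let $r(A)$ be the graph distance in $A$ from the root vertex to the hole. The complement $A^\circ$ of the closed hole is a topological disk. Uniformize it by $\DD$, with the center of the root face at $0$, and let $\lambda_A$ be the logarithm of the conformal factor.

A {\bf copy} of $A$ in $\M_n$ is an embedding of $A^\circ$ that takes squares to squares and avoids $\infty$. It induces a univalent map $\Phi:\DD\to\C$, and
\begin{equation}\label{eq:cov}
\lambda_n\circ\Phi=\lambda_A-2\log|\Phi'|\,.
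\end{equation}
The {\bf center} of the copy is $\Phi(0)$, its {\bf size} is $|\Phi'(0)|$, and its {\bf level} is the integer $j$ with $2^{-j}\le|\Phi'(0)|<2^{1-j}$.

We produce patches by Budd's edge peeling \cite{Bu16,Cu23}, started from an oriented edge $x$ of $\M_n$ or from the root of $\M_\infty$. At each step the whole map is obtained by gluing into the hole of the current patch a quadrangulation with a general boundary, which we call the exterior. The first patch is the square to the left of $x$. At each step we pick, by a fixed rule, a vertex of the hole at distance $r(A)$ from the root and an edge of the hole incident to it. Either a new square is attached along this edge, or the edge is glued to another edge of the hole. The second case splits the hole in two, and we fill in the part that does not contain $\infty$. In $\M_n$ the exploration dies when it reaches the face containing $\infty$.

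During the exploration $r(A)$ never decreases. All vertices of the hole are within distance $r(A)+2$ of the root, and every vertex of the whole map at distance less than $r(A)$ from the root lies in $A^\circ$. The half-perimeter increases by at most one per step. For $\ell\ge2$, let $\tau_\ell$ be the first time at which it equals $\ell$, and let $H_\ell=H_\ell(x)$ be the patch at that time. Let $\PP_\ell$ be the law of $H_\ell$ in $\M_\infty$. We use three known facts about $\M_\infty$.
\begin{enumerate}
\item[(F1)] Given the exploration up to a stopping time, the law of the exterior depends only on the current half-perimeter. So does the law of the future increments of the half-perimeter and of the number of faces \cite{Bu16,Cu23}.
\item[(F2)] The variables $|H_\ell|/\ell^2$ and $(\tau_{2\ell}-\tau_\ell)/\ell^{3/2}$ are tight in $(0,\infty)$. This follows from the scaling limit of the perimeter and volume processes \cite{CL17,Bu16}.
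\item[(F3)] The number of faces within distance $r$ of the root is at least $cr^4$ with probability tending to $1$ as $c\to0$, uniformly in $r$ \cite{LM10}.
\end{enumerate}

\begin{lemma}\label{lem:count}
Let $x_1,\dots,x_k$ be independent uniform oriented edges of $\M_n$.
\begin{enumerate}
\item[(a)] If $|A|\le n/2$, the probability that the exploration from $x_1$ visits $A$ is at most $C$ times the same probability in $\M_\infty$.
\item[(b)] If $k$ is fixed and $\ell=o(\sqrt n)$, then with probability tending to $1$ the patches $H_\ell(x_i)$ are defined and share no face. Their joint law is within total variation distance $o(1)$ of $\PP_\ell^{\otimes k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Tutte's formula \cite{Tu62}, the number of planar maps with $m$ quadrangles and $k$ further labeled and rooted faces, of degrees $2\ell_1,\dots,2\ell_k$, is
$$Z(\ell_1,\dots,\ell_k;m)=\frac{3^m\,(2m+L-1)!}{m!\,(m+L+2-k)!}\prod_i\ell_i\binom{2\ell_i}{\ell_i}\,,\qquad L=\sum_i\ell_i\,.$$
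Let $A_1,\dots,A_k$ be possible states of the exploration, with these half-perimeters, and let $m=n-\sum|A_i|$. If we glue them into such a map and put $\infty$ in one of its $m$ quadrangles, then the $i$th exploration visits $A_i$. So the probability that the explorations visit these patches, and that the patches share no face, is
\begin{equation}\label{eq:count}
\frac{m\,Z(\ell_1,\dots,\ell_k;m)}{(4n)^{k-1}\,n\,Z(2;n-1)}\,.
\end{equation}
Put $\omega(\ell)=2^\ell\ell\binom{2\ell}\ell$. When $L=o(\sqrt m)$, Stirling's formula gives
$$Z(\ell_1,\dots,\ell_k;m)\sim\frac{12^mm^{k-7/2}}{2\sqrt\pi}\prod_i\omega(\ell_i)\,.$$
If also $m\sim n$, then \eqref{eq:count} is asymptotic to $\prod_i\frac14\omega(\ell_i)12^{-|A_i|}$. In particular, the exploration of $\M_\infty$ visits a possible state $A$ of half-perimeter $\ell$ with probability
\begin{equation}\label{eq:visit}
\tfrac14\,\omega(\ell)\,12^{-|A|}\,.
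\end{equation}
Together with (F2) this proves (b). Part (a) follows from \eqref{eq:count}, \eqref{eq:visit} and the bound $\binom{2m+\ell}m\le C2^{2m+\ell}/\sqrt m$, which holds for all $\ell$.
\end{proof}

\begin{lemma}\label{lem:dense}
For every $\e>0$ and all small enough $\theta>0$ there is $\delta>0$ with the following property. Let $n$ be large, let $\theta\le\ell/\sqrt n\le2\theta$, and let $E$ be any set of patches with $\PP_\ell(E)\ge1/4$. Then with probability at least $1-\e$:
\begin{enumerate}
\item[(a)] for a uniform $x$, the patch $H=H_\ell(x)$ satisfies $r(H)\le\e n^{1/4}$, has spherical diameter at most $\e$, and has size at least $\delta$;
\item[(b)] every spherical disk of radius $\e$ contains a copy of a patch from $E$ of size at least $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Recall that $\mu_h$ has full support and no atoms. By Theorem \ref{thm:input}, for every $t>0$ and small enough $t'>0$ the following two implications are likely. If $r(H)\ge tn^{1/4}$, then $H$ contains the spherical disk of radius $t'$ about its center and $|H|\ge t'n$. If $r(H)\le t'n^{1/4}$, then $H$ has spherical diameter at most $t$ and $|H|\le tn$. For the second, note that the boundary of $H$ lies in a small disk that avoids $\infty$, and so $H$ lies in that disk too. By Lemma \ref{lem:count}(b) and (F2) it is likely that $\theta^2/C\le|H|/n\le C\theta^2$. The upper bound forces $r(H)/n^{1/4}$, and hence the diameter, to be small. The lower bound keeps $r(H)/n^{1/4}$, and hence the size, away from zero.

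(b) Fix a small $t$. Cover the sphere by finitely many disks, so small that it is likely that each has graph diameter at most $tn^{1/4}$. Take $m$ large compared to their number. Take $k$ so large that it is likely that each disk contains $m$ of the edges $x_1,\dots,x_k$. For small $\theta$ it is likely that the patches $H_\ell(x_i)$ share no face, that each has $r(H_\ell(x_i))\le tn^{1/4}/k$, and that at least $k/8$ of them belong to $E$.

On the event that they share no face, cut the $k$ patches out and glue them back, with their roots, in a uniformly random order. This preserves the uniform distribution on this event. The chance that none of the positions in a given disk receives a patch from $E$ is at most $(7/8)^m$. A path can be rerouted so that it crosses each patch at most once, through its root. So the distances between the $k$ positions grow by at most $Ctn^{1/4}$. It is therefore likely that in the new map every marked edge is within distance $Ctn^{1/4}$ of a marked edge whose patch is in $E$. The same must hold in the original map. Now (b) follows from (a) and Theorem \ref{thm:input}(a).
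\end{proof}

\begin{lemma}\label{lem:speed}
The following hold in $\M_\infty$ for large $\ell$.
\begin{enumerate}
\item[(a)] For every $\eta>0$ there is $\delta>0$, independent of $\ell$, such that almost surely
$$\Prob\big(r(H_{2\ell})\ge r(H_\ell)+\delta\sqrt\ell\ \big|\ H_\ell\big)\ge1-\eta\,.$$
\item[(b)] $\Prob(r(H_\ell)>t\sqrt\ell)\le Ce^{-ct}$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) While $r(A)$ stays constant, the number of vertices of the hole at distance $r(A)$ cannot increase. Suppose the half-perimeter is $p\ge2$. By \eqref{eq:visit}, with probability $\omega(p-1)/\omega(p)\ge1/12$ the next step glues the two edges at the chosen vertex, which removes that vertex from the hole. If $p=1$, the next step gives $p=2$. So the expected time spent at any one value of $r(A)$ before $\tau_{2\ell}$ is at most $C\ell$. Given $H_\ell$, the expected number of steps in $[\tau_\ell,\tau_{2\ell}]$ with $r(A)<r(H_\ell)+\delta\sqrt\ell$ is thus at most $C\delta\ell^{3/2}$. By (F1), the variable $\tau_{2\ell}-\tau_\ell$ is independent of $H_\ell$. Now use (F2) and Markov's inequality.

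(b) Choose $C_1$ and then $C_2$ so that each of the following has probability at least $7/8$: that $|H_\ell|\le C_1\ell^2$, and that more than $2C_1\ell^2$ faces are within distance $C_2\sqrt\ell$ of the root. Let $2\le p\le\ell$. With probability at least $3/4$, the exterior of $H_p$ has more than $C_1\ell^2$ faces within distance $C_2\sqrt\ell$ of its boundary. With probability at least $7/8$, at most $C_1\ell^2$ faces are added between $\tau_p$ and $\tau_\ell$. By (F1), both bounds hold from any stopping time before $\tau_\ell$ at which the half-perimeter is $p$. So from any such time, with probability at least $1/2$ we reach $\tau_\ell$ before $r(A)$ has grown by $C_2\sqrt\ell+10$. Iterating gives (b).
\end{proof}

\subsection{Patches near every point}

Let $E$ be a set of patches. An {\bf $M$-collar} of type $E$ around $H_\ell$ consists of
\begin{itemize}
\item an open subset $V$ of the surface, disjoint from the closure of $H_\ell$, and a conformal embedding $\psi:V\to\C$;
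\item a compact connected set $\Gamma\subset V$ separating $H_\ell$ from $\infty$, such that $\psi(\Gamma)$ has diameter at most $M$ and $\psi(V)$ is its open $1$-neighborhood;
\item a copy in $V$ of a patch from $E$ which, in the coordinate $\psi$, lies within distance $1/2$ of $\Gamma$ and has size at least $1/M$.
\end{itemize}
By Koebe's distortion theorem, the modulus of the derivative of a univalent function on $\psi(V)$ varies by at most a factor $C_M$ on the $1/2$-neighborhood of $\psi(\Gamma)$. So, when the whole surface is uniformized, the center $z_0$ and size $s$ of the copy satisfy
\begin{equation}\label{eq:collar}
H_\ell\subset B(z_0,C_M\,s)\,.
\end{equation}

\begin{lemma}\label{lem:collar}
For every $\eta>0$ there are $\delta,M>0$ and an integer $b$ with the following property. Let $\ell$ be a large power of $2$ and let $\PP_{2^{-b}\ell}(E)\ge1/4$. In $\M_\infty$, given $H_\ell$, the event
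\begin{equation}\label{eq:success}
\begin{gathered}
r(H_{2\ell})\ge r(H_\ell)+\delta\sqrt\ell\,,\text{ and}\\
H_{2\ell}^\circ\text{ contains an $M$-collar of type $E$ around }H_\ell
\end{gathered}
\end{equation}
has conditional probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Let $G_1$ be the first condition in \eqref{eq:success}, with $\delta$ given by Lemma \ref{lem:speed}(a) for $\eta/4$. Let $G_2$ be the event that there is an $M$-collar of type $E$ all of whose points are within graph distance $\delta\sqrt\ell/2$ of $H_\ell$. The event $G_1\cap G_2$ implies \eqref{eq:success} and is determined by $H_{2\ell}$. The event $G_2$ depends only on the exterior of $H_\ell$, so it is independent of $H_\ell$. It therefore suffices to prove $\Prob(G_1\cap G_2)\ge1-\eta/2$.

By Lemma \ref{lem:count}(b) we may work in $\M_n$, where $n=\lfloor\ell^2/\theta^2\rfloor$ and $\theta$ is small, and show that $G_2$ is likely there. It is likely that $H_\ell\subset B(0,R)$ for large $R$. For small $t$ it is then likely that every point within Euclidean distance $3t$ of $H_\ell$ is within graph distance $\delta\sqrt\ell/2$ of it. Let $\Gamma$ be the outer boundary of the closed $2t$-neighborhood of $H_\ell$, let $V$ be the open $t$-neighborhood of $\Gamma$, and let $\psi(z)=z/t$. For large $b$, Lemma \ref{lem:dense}(b) provides a copy of a patch from $E$ within distance $t/2$ of $\Gamma$, with size bounded below. Finally take $M$ large.
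\end{proof}

From now on, $J=J(n)$ is the integer with $4^J\le n<4^{J+1}$.

\begin{prop}\label{prop:everywhere}
There is a universal constant $M$ such that for all $R,\e>0$ there is $k_0$ with the following property. Let $n$ be large, and for $1\le i\le J/2$ let $E_i$ be any set of patches of half-perimeter $2^{J-i}$ with $\PP_{2^{J-i}}(E_i)\ge1/4$. With probability at least $1-\e$, the following holds for every $k\in[k_0,J/2]$ and every $z\in B(0,R)$ outside a set of Lebesgue measure $2^{-k}$.

For at least $0.9k$ indices $i\le k$, there is a copy of a patch from $E_i$ whose level $j$ is in $[k/M,3k)$ and whose center is within $M2^{-j}$ of $z$. At most $M$ of these copies have the same level.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:collar} with $\eta=32^{-100}$, and put $\ell_i=2^{J-i+b}$. Stage $i$ of an exploration runs from $\tau_{\ell_i}$ to $\tau_{2\ell_i}$. It succeeds if \eqref{eq:success} holds with $\ell=\ell_i$ and $E=E_i$.

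Stop each exploration when $r(A)$ first exceeds $tn^{1/4}$. Argue as in Lemma \ref{lem:dense}(a): for small $t$ it is likely that, for all $x$ in $B(0,R+1)$ at once, the stopped patch is defined, has at most $n/2$ faces, and has Euclidean diameter less than $1$. Call $x$ {\bf $k$-good} if the stopped exploration completes all the stages $i\in[k/100,k]$ and at most $k/100$ of them fail. By Lemmas \ref{lem:collar} and \ref{lem:speed}(b), for $k\ge k_0$ the root of $\M_\infty$ fails to be $k$-good with probability at most
$$2^k\eta^{k/100}+C\exp(-ct2^{k/200})\le2\cdot16^{-k}\,.$$

For each $k\in[k_0,J/2]$, sample $8^k$ independent uniform oriented edges of $\M_n$. By Lemma \ref{lem:count}(a) and a union bound, it is likely that for every $k$ all the sampled edges in $B(0,R+1)$ are $k$-good. Apply Theorem \ref{thm:input}(b) with $r=\delta\sqrt{\ell_k}/2$. Each class contains a fraction at least $c2^{-5k/2}$ of the edges, so it is also likely that for every $k$ the sample meets every class.

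Assume that these events occur, and let $z\in B(0,R)$. There is a sampled edge $x$ within distance $r+4$ of $z$. By Theorem \ref{thm:input}(a) we may assume that it lies in $B(0,R+1)$, so it is $k$-good. After its first successful stage in $[k/100,k]$, the explored patch has $r(A)\ge2r$ and so includes all faces containing $z$. Each later successful stage gives a collar around these faces. We obtain at least $0.97k$ disjoint copies, each of which has size $s<1$ and, by \eqref{eq:collar}, center within $Cs$ of $z$. By Koebe's theorem each contains the disk of radius $s/4$ about its center. Comparing areas, we see that boundedly many of them have any given level. So for large $M$ at most $k/100$ of them have level below $k/M$, and we discard these.

For a given $k$ we have used at most $k8^k$ copies in all. The points $z$ that use a copy of level at least $3k$ therefore have measure at most $Ck8^k64^{-k}\le2^{-k}$.
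\end{proof}

The next lemma is deterministic. It turns these copies into an approximate partition of unity.

\begin{lemma}\label{lem:partition}
Let $\mathcal A$ be a finite family of copies with nonnegative levels. Let $G_j(z)$ be the number of $i<j$ such that some member of level $i$ has its center within $M2^{-i}$ of $z$. There are functions $p_A\ge0$ for $A\in\mathcal A$, and a constant $\kappa=\kappa(M)>0$, with the following properties.
\begin{enumerate}
\item[(a)] The functions $w_j=1-\sum_{{\rm level}(A)<j}p_A$ are nonnegative, $\Lip(w_j)\le8\cdot2^j$, and $\int e^{-|z|}w_je^{\kappa G_j}\le2\pi$.
\item[(b)] If $A$ has level $j$ and map $\Phi$, then $p_A$ is supported in $B(\Phi(0),2^{-j})$, and for all locally integrable $\psi$ and Lipschitz $g$,
$$|(\psi,gp_A)|\le C\,\|\psi\circ\Phi\|_*\int\big(|g|+2^{-j}\Lip(g)\big)\,p_A\,.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Among the members of level $j$, select a maximal subfamily whose centers $z_A$ are $2^{-j}$-separated. Put $f_A(z)=\frac12(1-8\cdot2^j|z-z_A|)_+$ for the selected members and $f_A=0$ for the others, and let $f_j$ be the sum of these functions. Define $w_0=1$, $w_{j+1}=w_j(1-f_j)$, and $p_A=w_jf_A$ for $A$ of level $j$. Since $f_j\le1/2$, we have $|\nabla\log w_j|\le8\cdot2^j$.

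Let $\tilde f_j$ be a $2^j$-Lipschitz function with values in $[0,1]$ that equals $1$ within distance $(M+1)2^{-j}$ of the selected centers and vanishes beyond distance $(M+2)2^{-j}$. For $\kappa\le1$, the function $u_j=e^{-|z|}w_j\exp(\kappa\sum_{i<j}\tilde f_i)$ satisfies $|\nabla\log u_j|\le10\cdot2^j$. So it varies by a bounded factor on each disk $B(z_A,(M+2)2^{-j})$, whence $\int u_j\tilde f_j\le C_M\int u_jf_j$. For $\kappa\le1/(2C_M)$ we get
$$\int u_{j+1}\le\int u_j(1-f_j+2\kappa\tilde f_j)\le\int u_j\,.$$
As $G_j\le\sum_{i<j}\tilde f_i$, this proves (a).

The function $p_A$ vanishes outside $B(z_A,2^{-j}/8)$, and $w_j$ varies by a bounded factor on this disk. Hence $\Lip(gp_A)\le C8^j\int(|g|+2^{-j}\Lip(g))p_A$. By Koebe's theorems the disk lies in $\Phi(\frac12\DD)$, and $|\Phi'|+|\Phi''|\le C2^{-j}$ on $\frac12\DD$. So $((gp_A)\circ\Phi)|\Phi'|^2$ vanishes outside $\frac12\DD$ and has Lipschitz constant at most $C8^{-j}\Lip(gp_A)$. A change of variables gives (b).
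\end{proof}

Suppose that for every non-exceptional $z$ the family $\mathcal A$ contains at least $0.4k$ of the copies given by Proposition \ref{prop:everywhere}. Then $G_{3k}(z)\ge0.4k/M$ for these $z$, and so
\begin{equation}\label{eq:decay}
\int_{B(0,R)}w_{3k}\le Ce^{-ck}\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

We do not yet know the order of the fluctuations of $\lambda_n$, so we begin by giving it a name. For $j\ge1$ let
$$s_j=1+\inf\big\{s:\ \PP_{2^j}(\|\lambda_A-b\|_*\le s)\ge2/3\text{ for some }b\in\mathbb R\big\}\,,$$
and choose $b_j$ with $\PP_{2^j}(\|\lambda_A-b_j\|_*\le s_j)\ge2/3$. Put $b_0=b_1$ and
$$\sigma_j=\max_{1\le i\le j}\big(s_i+|b_i-b_{i-1}|\big)\,,\qquad X_n=\frac{\lambda_n-b_J}{\sigma_J}\,.$$
We will show that $X_n$ is tight, identify its limits, and then deduce that $\sigma_j$ is bounded.

We also need to pass from the sphere back to patches. By Lemmas \ref{lem:count}(b) and \ref{lem:dense}(a), there are an integer $m_0$ and a set $D_0\Subset U$ with the following property. If $j$ is large and $4^{j+m_0}\le n\le4^{j+m_0+1}$, then a patch $A$ of law $\PP_{2^j}$ can be coupled with $\M_n$ so that, with probability at least $0.9$, the set $D_0$ contains a copy of $A$ of size at least $c$. By Koebe's theorems, the map $\Phi$ of this copy satisfies
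\begin{equation}\label{eq:transfer}
\|\psi\circ\Phi\|_*\le C\|\psi\|_{D_0}\ \text{ for all }\psi\,,\qquad\big|\log|\Phi'|\big|\le C\ \text{ on }\tfrac12\DD\,.
\end{equation}

\begin{lemma}\label{lem:tight}
The fields $X_n$ are tight in $H^{-s}_\loc(\C)$ for every $s>0$.
\end{lemma}

\begin{proof}
Fix $R$. We work on the event of Proposition \ref{prop:everywhere} for the radius $R+1$ and the sets $E_i=\{\|\lambda_A-b_{J-i}\|_*\le s_{J-i}\}$. By Lemma \ref{lem:crude} and the bound $|b_J|\le|b_1|+J\sigma_J$, we may also assume $\|X_n\|_{L^2(B(0,R))}\le CJ$.

Let $k_0\le K\le J/(3M)$. Let $\mathcal A$ consist of the copies of patches from the sets $E_i$ whose level $j$ satisfies $j\ge K$ and $i\le Mj$. For such a copy, \eqref{eq:cov} and $|b_{J-i}-b_J|\le i\sigma_J$ give $\|X_n\circ\Phi\|_*\le Cj$. For $MK\le k\le J/2$ the family contains all the copies given by the proposition. So by \eqref{eq:decay}, $\int_{B(0,R+1)}w_j\le Ce^{-cj}$ for $3MK\le j\le j_*:=3\lfloor J/2\rfloor$.

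Let $g$ be Lipschitz and vanish outside $B(0,R)$. Write $g$ as $gw_{j_*}$ plus the sum of $gp_A$ over the levels below $j_*$. By Lemma \ref{lem:partition}(b), the levels below $3MK$ contribute at most $CK(\|g\|_1+2^{-K}\Lip(g))$ to $(X_n,g)$, and a higher level $j$ contributes at most $Cje^{-cj}\Lip(g)$. By the Cauchy--Schwarz inequality, $gw_{j_*}$ contributes at most $CJe^{-cJ}\Lip(g)$. Thus, simultaneously for all such $g$ and $K$,
$$|(X_n,g)|\le CK\|g\|_1+Ce^{-cK}\Lip(g)\,.$$

Let $\zeta\in C_c^\infty(B(0,R))$, and let $\chi_t$ be a standard mollifier at scale $t\le1$. If $t\ge n^{-c}$, we may take $g=\zeta\,\chi_t(z-\cdot)$ and $K=k_0+\lceil C\log(1/t)\rceil$ to obtain
$$\|(\zeta X_n)*\chi_t\|_2\le C\log(2/t)\,.$$
For smaller $t$ this follows from the $L^2$ bound on $X_n$. By Plancherel's theorem, the frequencies below $c/t$ contribute at most $C\log(2/t)$ to the $L^2$ norm of $\zeta X_n$. Hence $\zeta X_n$ is bounded in $H^{-s}$ for every $s>0$, and Rellich's theorem gives tightness.
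\end{proof}

\begin{lemma}\label{lem:identify}
Suppose that along a subsequence $(\mu_n,X_n)\to(\mu_h,X)$ in law and $1/\sigma_J\to\beta$. Then $Y=X-\frac{2\beta}Qh$ is a deterministic constant.
\end{lemma}

\begin{proof}
We may assume that the convergence is almost sure. Choose $N=N(n)$ with $N/n\to0$ so slowly that \eqref{eq:slow} holds with $\e_n=N/n$. We also require it to hold, in some coupling, for $\M_{n_i}$ and $N/n_i$, where $n_i=4^{J-i+m_0}$ and $i$ is any fixed integer.

For a patch $A$ and $w\in\frac12\DD$, let $\rho_A(w)$ be the radius of the disk about $w$ over which $e^{\lambda_A}$ has integral $N$, truncated at $1/4$. Define
$$\xi_n=\lambda_n+2\log\rho^{\mu_n}_{N/n}\,,\qquad\xi_A=\lambda_A+2\log\rho_A\,.$$
These fields are almost conformally invariant. Indeed, a univalent map $\Phi$ of $\DD$ takes a small disk $B(w,r)$ to a set lying between the disks about $\Phi(w)$ of radii $(1\pm Cr)|\Phi'(w)|r$. So \eqref{eq:cov} shows that for every copy of $A$,
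\begin{equation}\label{eq:scalar}
\xi_n\circ\Phi=\xi_A+o(1)\ \text{ on }\tfrac12\DD\,,\qquad\text{provided that }\sup\rho_A=o(1)\,.
\end{equation}
Put $v_n=b_J-\frac35\log(n/N)-c_0$, and let $Y_n=(\xi_n-v_n)/\sigma_J$ and $Y_A=(\xi_A-v_n)/\sigma_J$. Then $Y_n=X_n-\Lambda_{N/n}[\mu_n]/\sigma_J$, so $\|Y_n-Y\|_D\to0$ in probability for all $D\Subset U$.

Fix $i$ and let $A$ have law $\PP_{2^{J-i}}$. Apply \eqref{eq:transfer} and \eqref{eq:slow} in $\M_{n_i}$. For large $n$, with probability at least $0.85$,
\begin{equation}\label{eq:rhoA}
\sup\rho_A\le\delta_n\qquad\text{and}\qquad\big\|2\log\rho_A+\tfrac35\log(n_i/N)\big\|_*\le C\,.
\end{equation}
Here $\delta_n\to0$ is deterministic and $C$ does not depend on $i$. Combining this with the definition of $b_{J-i}$, we find that the set
$$E_i=\big\{\sup\rho_A\le\delta_n,\ \|Y_A-y_i\|_*\le C\big\}\,,\qquad y_i=\frac{b_{J-i}-b_J+\frac35\log(n/n_i)}{\sigma_J}\,,$$
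has probability at least $1/2$. Note that $|y_i|\le Ci$. In the rest of the proof we let $n\to\infty$ and then $k\to\infty$, and $o(1)$ denotes a quantity that tends to $0$ in probability in this limit. When we apply Proposition \ref{prop:everywhere}, we impose no condition for $i>k$.

\emph{Step 1: $Y$ is a bounded function on $U$.} Let $y$ be a median of $y_1,\dots,y_k$. Let $\mathcal A$ consist of the copies with level in $[k/M,3k)$ of patches from those $E_i$, $i\le k$, for which $y_i\ge y$. By Proposition \ref{prop:everywhere}, the bound \eqref{eq:decay} holds for $w=w_{3k}$ with probability tending to $1$. Let $g\in C_c^\infty(U)$ be nonnegative with integral $1$. By \eqref{eq:scalar} and Lemma \ref{lem:partition}(b), applied to $Y_n-y_i$,
$$(Y_n,g)\ge y\int g(1-w)-C-o(1)+(Y_n,gw)\,,$$
where $C$ does not depend on $g$. We have $|y|\int gw=o(1)$. Also $(Y_n-Y,gw)=o(1)$, because $\Lip(gw)=O(8^k)$ uniformly in $n$. Finally $(Y,gw)=o(1)$, because $Y\in H^{-s}_\loc$ for all $s>0$, while for small $s$
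$$\|gw\|_{H^s}\le\|gw\|_2^{1-s}\|gw\|_{H^1}^s=O\big(e^{-ck(1-s)}8^{ks}\big)\to0\,.$$
Thus $(Y,g)\ge y-C-o(1)$. Using instead the indices with $y_i\le y$ gives $(Y,g)\le y+C+o(1)$. Since $y$ does not depend on $g$, any two such functions satisfy $|(Y,g)-(Y,g')|\le2C$ almost surely. Hence $Y\in L^\infty(U)$.

\emph{Step 2: $Y$ is constant.} Fix a smooth radial $\chi\ge0$ supported in $\frac12\DD$ with integral $1$. Let $m_i$ be a median of $(Y_A,\chi)$ under $\PP_{2^{J-i}}$. By \eqref{eq:rhoA}, both of the sets
$$E_i^\pm=\big\{\sup\rho_A\le\delta_n,\ \pm((Y_A,\chi)-m_i)\ge0\big\}$$
have probability at least $1/4$. Apply Proposition \ref{prop:everywhere} to each of the two sequences, at a point $z$ chosen independently and uniformly in a set $D\Subset U$. With probability tending to $1$ this point is not exceptional. Almost surely it is a Lebesgue point of $Y$. So, uniformly over the copies that the proposition gives at $z$,
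$$(Y_A,\chi)=(Y_n\circ\Phi,\chi)+o(1)=(Y\circ\Phi,\chi)+o(1)=Y(z)+o(1)\,.$$
The second equality uses the upper bound on the level, and the third uses the lower bound. At least $0.8k$ indices $i\le k$ have copies from both $E_i^+$ and $E_i^-$, and for these $m_i=Y(z)+o(1)$. Hence $Y(z)$ is within $o(1)$ of a median of $m_1,\dots,m_k$, which is not random. So the law of $Y(z)$ is a point mass, and $Y$ is a deterministic constant on $U$. The same holds on $\C$, because no nonzero element of $H^{-1}_\loc$ is supported on a finite set.
\end{proof}

We now show that $\sigma_j$ is bounded. Let $n=4^{j+m_0}$, and suppose that $\|\lambda_n-b\|_{D_0}\le t$ with probability at least $0.9$, for some numbers $b$ and $t$. By \eqref{eq:cov} and \eqref{eq:transfer}, the event $\|\lambda_A-b\|_*\le C(t+1)$ has probability at least $0.8$ under both $\PP_{2^j}$ and $\PP_{2^{j-1}}$. This bounds $s_j$ and $s_{j-1}$. It also bounds $|b_j-b|$ and $|b_{j-1}-b|$, because events of probabilities $0.8$ and $2/3$ must intersect. Thus
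\begin{equation}\label{eq:bootstrap}
s_j+|b_j-b_{j-1}|\le C(t+1)\,.
\end{equation}
By Lemma \ref{lem:crude} we may take $t=O(j)$, so $\sigma_j=O(j)$. Suppose that $\sigma_j\to\infty$. By Lemmas \ref{lem:tight} and \ref{lem:identify} with $\beta=0$, the fields $X_n$ are tight and all their subsequential limits are deterministic constants. So we may take $t=o(\sigma_{j+m_0})$ in \eqref{eq:bootstrap}. This gives $\sigma_j=o(\sigma_{j+m_0})$, which contradicts $\sigma_j=O(j)$.

Hence $\sigma_j$ increases to a finite limit. The same two lemmas now show that $(\mu_n,\lambda_n-b_J)$ is tight, and that each subsequential limit has the form $(\mu_h,\frac2Qh+y)$ with $y$ deterministic. Define $a_n$ by
$$\E\arctan\big((\lambda_n,\chi)-a_n\big)=\E\arctan\big(\tfrac2Q(h,\chi)\big)\,.$$
Along any such subsequence $a_n-b_J\to y$. This proves the convergence.

It remains to estimate $a_n$. Let $n=4^{j+m_0}\le n'\le4n$, and define $\xi_n$, $\xi_{n'}$ and $\xi_A$ with a common $N$, where $N/n\to0$ slowly. By \eqref{eq:slow} and the convergence just proved, $\xi_n$ is within $o(1)$ of the constant $a_n-\frac35\log(n/N)-c_0$ in the seminorm $\|\cdot\|_{D_0}$, and likewise for $n'$. By \eqref{eq:transfer} and \eqref{eq:scalar}, under $\PP_{2^j}$ the variable $(\xi_A,\chi)$ is within $o(1)$ of each of the two constants with probability at least $0.8$. So $a_{n'}-a_n=\frac35\log(n'/n)+o(1)$. Summing over $j$ gives $a_n=(\frac35+o(1))\log n$. \qed

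\subsection{Proof of Theorem \ref{thm:mesh}}

Run the proof of Proposition \ref{prop:everywhere} with $R=2$, with $k=\lfloor J/2\rfloor$, and with no conditions on the patches. For every $z\in B(0,2)$, exceptional or not, it produces a collar around the faces containing $z$ whose copy has level at least $k/M$. By \eqref{eq:collar} these faces have diameter at most $C2^{-k/M}\le n^{-c}$. The rest of the sphere is handled by the spherical isometry $z\mapsto1/z$, which exchanges two marked points and so preserves the law of the embedding. \qed

\subsection{Proof of Theorem \ref{thm:infinite}}\label{sec:infinite}

By Lemma \ref{lem:collar}, for some $M$ there are almost surely infinitely many disjoint $M$-collars around the root face of $\M_\infty$. By \eqref{eq:collar}, the sizes of their copies are bounded below in any uniformization. The unit disk has no room for these copies, so the surface is conformally equivalent to $\C$.

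Fix $\e>0$. Let $x$ be a uniformly chosen side of the face of $\M_n$ that contains $0$, and let $\ell=\lceil\theta\sqrt n\rceil$. By Lemmas \ref{lem:count}(b) and \ref{lem:dense}(a), for small $\theta$ and $\delta$ we can couple $\M_n$ with $\M_\infty$ so that the following holds with probability at least $1-\e$: the two patches $H_\ell$ agree, and in $\M_n$ this patch contains the disk of radius $\delta$ about its center $z_n$. Note that $z_n\to0$ in probability. Take $n=\lceil KN\rceil$, with $K$ so large that $\rho^{\mu_n}_{N/n}(z_n)\le\delta/100$ with probability at least $1-\e$.

On the intersection of these events, let $\Psi_N$ be the conformal map that takes the patch in $\M_\infty$, embedded with $R=1$, to the patch in $\M_n$. By Koebe's theorems, $\Psi_N$ is defined on $\DD$ and $|\Psi_N'(0)|$ is comparable to $\rho^{\mu_n}_{N/n}(z_n)$, which is tight in $(0,\infty)$. Moreover,
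$$\lambda_{N,1}=\lambda_n\circ\Psi_N+2\log|\Psi_N'|\qquad\text{on }\DD\,.$$
By Theorem \ref{thm:main}, every sequence $N\to\infty$ has a subsequence along which, outside an event of probability $2\e$, this field converges in law modulo constants to $\frac2Qh\circ\Psi+2\log|\Psi'|$. Here $\Psi$ is a random univalent map of $\DD$ with $\Psi(0)=0$, which may depend on $h$.

Modulo constants we have $\lambda_{N,R}=\lambda_{N,1}(\cdot/R)$, so it remains to zoom in at $0$. As $R\to\infty$, the maps $R\Psi(\cdot/R)$ converge locally uniformly to $z\mapsto\Psi'(0)z$, and $\log|\Psi'(\cdot/R)|$ converges to a constant. The law of $\gff$ modulo constants is invariant under scaling, and its germ $\sigma$-field at $0$ is trivial. So by \eqref{eq:h}, the field $h(\cdot/R)$ converges in law modulo constants to $\gff-\gamma\log|\cdot|$, and it is asymptotically independent of any fixed random variable, in particular of $\Psi'(0)$. The limiting law is invariant under $z\mapsto az$ for every $a\in\C\setminus\{0\}$. Hence $h\circ\Psi(\cdot/R)$ has the same limit. Since $\e$ was arbitrary, the theorem follows. \qed

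\end{document}
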